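\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\cG}{\mathbb{G}}
\newcommand{\cGh}{\widehat{\mathbb{G}}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Gq}{\mathsf{G}_q}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\ot}{\otimes}
\newcommand{\otalg}{\otimes_{\mathrm{alg}}}
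\newcommand{\id}{\mathrm{id}}
\newcommand{\de}{\Delta}
\newcommand{\deh}{\hat{\Delta}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\veps}{\varepsilon}
\newcommand{\omu}{\overline{\mu}}
\newcommand{\At}{\widetilde{A}_\mu}
\newcommand{\hon}{H^\infty(\cGh,\mu)}
\newcommand{\cst}{C$^*$}
\DeclareMathOperator{\Irred}{Irred}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{center}
{\LARGE\bf Martin boundaries of quantum groups monoidally equivalent with a $q$-deformation and their relation to Poisson boundaries}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent De Rijdt and Vander Vennet showed that a monoidal equivalence transports Poisson and Martin boundaries. We identify the Martin boundary of the dual of every compact quantum group that is monoidally equivalent with a $q$-deformation of a compact semisimple Lie group, $0<q<1$, under a moment condition that cannot be omitted. This includes $\SU_q(n)$ for all $n$. We also prove, for every discrete quantum group, that the Poisson boundary is the weak closure of the Martin boundary, as conjectured by Neshveyev and Tuset.
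\end{abstract}

\section*{Introduction}

A monoidal equivalence, in the sense of Bichon, De Rijdt and Vaes \cite{BDV}, identifies the representation categories of two compact quantum groups. De Rijdt and Vander Vennet \cite{DV} turned it into a bijection between actions, and showed that this bijection matches the Poisson and Martin boundaries of the duals. The bijection was later extended to regular locally compact quantum groups \cite{BC}, and the boundaries were given a categorical form in \cite{NY2,J1}. All these results transport a boundary once it is known. In this article we strengthen the boundary theorems of \cite{DV}. We compute the transported Martin boundary for $q$-deformations of any rank, and we show that the Martin boundary always determines the Poisson boundary.

The Poisson boundary was introduced by Izumi \cite{Iz}. For the dual of a $q$-deformation $\Gq$ it is the quantum flag manifold $\T\backslash\Gq$, by \cite{Iz,INT,To}. For a quantum group monoidally equivalent with $\Gq$ it is the corresponding homogeneous space of the link algebra \cite[Theorem 9.3]{DV}.

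Much less is known about the Martin boundary. Neshveyev and Tuset \cite{NT1} defined it and computed it for $\SU_q(2)$. The quantum groups $A_o(F)$ were treated in \cite{VVe,VVa} and \cite[Theorem 10.2]{DV}, and $A_u(F)$ by Malacarne and Neshveyev \cite{MN}. The case of $\SU_q(n)$ is recorded as unknown in \cite{DV,VVa}, and to our knowledge no $q$-deformation of a simple group of rank at least two has been treated since.

Theorem \ref{thm.main} gives the answer for all quantum groups monoidally equivalent with some $\Gq$, $0<q<1$. The Martin boundary is a continuous field of \cst-algebras. Its base records the direction in which a dominant weight tends to infinity and its distance to each wall of the Weyl chamber. Far from all walls, the fibre is the quantum flag manifold, or its analogue in the link algebra. At finite distance from a wall, it is the endomorphism algebra of a vector bundle over a partial flag manifold. This resembles the description of the Martin compactification of a symmetric space by Guivarc'h, Ji and Taylor \cite{GJT}.

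In higher rank we assume the condition of Ney and Spitzer \cite{NS}, which every finitely supported measure satisfies. In rank one a first moment suffices, so that \cite[Theorem 10.2]{DV} is a special case. One would like to have no moment condition at all. Proposition \ref{prop.counter} shows that the resulting statement is false, already for $\SU_q(2)$. We do not determine the weakest possible condition.

Our second result needs no moment condition and holds for every discrete quantum group. Neshveyev and Tuset \cite{NT2} conjectured that a transient quantum random walk converges to its Martin boundary. Jordans \cite{J1} proved this for $\SU_q(2)$ and showed that it is stable under monoidal equivalence. The general relation between the two boundaries remained open, see the introduction of \cite{MN}. Theorem \ref{thm.conv} proves the conjecture. As a consequence, the isomorphism of Poisson boundaries in \cite{DV} is the weak closure of the isomorphism of Martin boundaries.

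Several ideas in the proofs come from elsewhere. Section 3 combines Hunt's time reversal \cite{Hu} with an isometric dilation and the usual count of the jumps of a martingale. Lemma \ref{lem.CG} concerns the asymptotics of Clebsch--Gordan coefficients. Related estimates appear in \cite{VVe} in rank one, and in \cite{BGN}, where they are conjectured along rays of weights and verified for certain weights of $\SU(n)$. In section 5 we use the Bernoulli decomposition method of \cite{FM,Ig} and a Choquet--Deny argument as in \cite{Bi}. Earlier results on the classical walk on dominant weights are in \cite{Co,LLP}.

\section{Notations}

We write $\ot$ for tensor products of Hilbert spaces and minimal tensor products of \cst-algebras, and $\otalg$ for algebraic ones. We use leg numbering. Inner products are linear in the second variable, and $\cL(H)$ is the algebra of bounded operators on $H$. If $V$ is finite dimensional, the \emph{slices} of $T\in\cL(V)\ot A$ are the elements $(\omega\ot\id)(T)$ with $\omega\in\cL(V)^*$. Expectations are denoted by $\E$. Our conventions for quantum groups are those of \cite{DV}, and theorem numbers refer to its arXiv version.

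\section{Preliminaries}

\subsection*{Compact quantum groups and their duals}

Let $\cG$ be a compact quantum group, with reduced \cst-algebra $C(\cG)$, Hopf $^*$-algebra $\cC(\cG)$, co-unit $\epsilon$ and Haar state $h$. For $x\in\Irred(\cG)$ we have a unitary representation $U^x\in\cL(H_x)\ot C(\cG)$ and a positive matrix $Q_x$. The quantum dimension is $d(x)=\Tr Q_x=\Tr Q_x^{-1}$, and the trivial representation is $\veps$. Put $\psi_x=\Tr(Q_x\,\cdot)/d(x)$ and $\varphi_x=\Tr(Q_x^{-1}\,\cdot)/d(x)$. If $\sP$ is the projection of $H_x\ot H_y$ onto its isotypic component of type $z$, then
\begin{equation}\label{eq.ptrace}
(\varphi_x\ot\id)(\sP)=\mult(z,x\ot y)\,\frac{d(z)}{d(x)d(y)}\,1 .
\end{equation}

The dual $\cGh$ is described by the algebras $c_c(\cGh)\subset c_0(\cGh)\subset\ell^\infty(\cGh)$ of sections $x\mapsto a(x)\in\cL(H_x)$. It has minimal central projections $p_x$, comultiplication $\deh$, co-unit $\hat\epsilon$ and Haar weight $\hat h=\sum_x d(x)^2\psi_x$. The adjoint action is $\Ad(a)(x)=U^x(a(x)\ot1)(U^x)^*$. It satisfies $(\id\ot h)\Ad(a)(x)=\psi_x(a)1$, and its fixed points are the central elements.

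\subsection*{Poisson and Martin boundaries}

We refer to \cite{Iz,NT1} for what follows. Let $\mu$ be a probability measure on $\Irred(\cG)$. Put $\psi_\mu=\sum_x\mu(x)\psi_x$, $P_\mu=(\id\ot\psi_\mu)\deh$ and $\omu(x)=\mu(\overline x)$. On the center, $P_\mu$ defines a Markov chain with transition probabilities $p(x,y)$. For $a\in c_c(\cGh)$ and $b\in\ell^\infty(\cGh)$ we have
\begin{equation}\label{eq.dual}
\psi_x\circ P_\mu=\sum_y p(x,y)\psi_y ,\qquad \hat h(P_{\omu}(a)b)=\hat h(aP_\mu(b)).
\end{equation}
We always assume that $\mu$ is \emph{generating} and \emph{transient}, meaning that $m(x)=\sum_{n\ge0}\mu^{*n}(x)$ is nonzero and finite for every $x$.

The \emph{Poisson boundary} $\hon$ is the space of fixed points of $P_\mu$ in $\ell^\infty(\cGh)$. It is a von Neumann algebra for the product $f\cdot f'=\lim_nP_\mu^n(ff')$, and $\hat\epsilon$ is a faithful normal state on it.

Put $G_\mu=\sum_{n\ge0}P_\mu^n$. By \eqref{eq.dual}, the central element $g=G_{\omu}(p_\veps)$ is given by $g(x)=m(x)/d(x)^2$. The \emph{Martin kernel} $K(a)=G_{\omu}(a)g^{-1}$ maps $c_c(\cGh)$ into $\ell^\infty(\cGh)$. The \emph{Martin compactification} $\At$ is the \cst-algebra generated by $c_0(\cGh)$ and the range of $K$. The \emph{Martin boundary} is $A_\mu=\At/c_0(\cGh)$. Both boundaries carry actions of $\cG$ and $\cGh$, induced by $\Ad$ and $\deh$.

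The slices of $\deh(p_\veps)(p_s\ot1)$ span $\cL(H_{\overline s})$, and $P_{\omu}$ commutes with the maps $(\omega\ot\id)\deh$. So the range of $K$ is spanned by the slices of the elements
\begin{equation}\label{eq.Ds}
D_s=\deh(g)(p_s\ot g^{-1})\in\cL(H_s)\ot\At,\qquad s\in\Irred(\cG).
\end{equation}

\subsection*{Monoidal equivalence}

Let $\cG_1$ and $\cG_2$ be monoidally equivalent, and identify $\Irred(\cG_1)$ with $\Irred(\cG_2)$. The \emph{link algebra} $\cB$ of \cite{BDV} is spanned by the coefficients of unitaries $X^x\in\cL(H_x^2,H^1_x)\ot\cB$. It carries a left action $\delta_1$ of $\cG_1$ and a commuting right action $\delta_2$ of $\cG_2$. These extend to injective $^*$-homomorphisms on the reduced \cst-completion $B$.

If $\gamma$ is a reduced action of $\cG_1$ on a \cst-algebra $D$, with spectral subalgebra $\mathcal D$, we write $D\boxtimes B$ for the closure in $D\ot B$ of
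\[\{y\in\mathcal D\otalg\cB\mid(\gamma\ot\id)(y)=(\id\ot\delta_1)(y)\}.\]

\begin{theorem}[Prop.\ 8.3 and Thms.\ 8.2, 10.1 in \cite{DV}]\label{thm.DV}
The map given by $\Psi(b)(x)=X^x(b(x)\ot1)(X^x)^*$ intertwines $\Ad$ with $\id\ot\delta_2$, and $P_\mu$ with $P_\mu\ot\id$. It restricts to isomorphisms
\[c_0(\cGh_2)\to c_0(\cGh_1)\boxtimes B\qquad\text{and}\qquad\At(\cGh_2)\to\At(\cGh_1)\boxtimes B,\]
and to the analogous von Neumann algebraic isomorphism for the Poisson boundaries.
\end{theorem}

\subsection*{Examples: the $q$-deformations}

Let $\sG$ be a nontrivial compact connected semisimple Lie group, with maximal torus $\T$ and character lattice $\Lambda$. We give $\mathfrak a=\Lambda\ot\mathbb R$ a Weyl invariant inner product. Denote by $\Phi^+$ the positive roots, by $\rho$ their half sum, by $\al_i$ ($i\in I$) the simple roots and by $\Lambda_+$ the dominant weights. Write $\la_i=(\la,\al_i^\vee)$.

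Fix $q=e^{-\kappa}\in(0,1)$. By $\Gq$ we mean the Drinfeld--Jimbo deformation of $\sG$ \cite{NT3} or, for simply connected $\sG$, any of its twists $\sG_q^\tau$ \cite{NY1}. The twists include $\SU_{-q}(2)$. We use the following facts.
\begin{itemize}
\item $\Gq$ is coamenable. So $C(\Gq)$ is nuclear and $\epsilon$ is continuous on it.
\item $\Irred(\Gq)=\Lambda_+$, and $H_\la$ is the simple $U_q\mathfrak g$-module with unit highest weight vector $\xi_\la$. The torus $\T$ is a quantum subgroup and $H_\la$ has the classical character $\chi_\la$. So the fusion rules are classical.
\item $\deh(E_i)=E_i\ot k+k'\ot E_i$, where $k,k'$ act by nonzero scalars on weight spaces, and similarly for $F_i$.
\item $Q_\la=q^{2\rho}$, where $q^y$ acts on vectors of weight $\gamma$ as $q^{(y,\gamma)}$. To arrange this sign, we interchange positive and negative roots, and $E_i$ and $F_i$, if necessary.
\end{itemize}

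For $S\subset I$, the torus and the $E_i,F_i$ with $i\in S$ define the \emph{Levi subgroup} $\bL_S$, with restriction map $r_S:\cC(\Gq)\to\cC(\bL_S)$. Let $\Phi_S^+$ be its positive roots and $\rho_S$ their half sum. The vector $\rho^S=\rho-\rho_S$ is orthogonal to $\al_i$ for $i\in S$, and $(\rho^S,\al_i)>0$ for $i\notin S$.

The irreducible representations $W^S_\nu$ of $\bL_S$ are labeled by the \emph{$S$-dominant} $\nu\in\Lambda$, those with $\nu_i\ge0$ for $i\in S$. They have characters $\chi^S_\nu$ and quantum dimensions
\begin{equation}\label{eq.weyl}
d_S(\nu)=\Tr_{W_\nu^S}(q^{-2\rho_S})=\prod_{\al\in\Phi_S^+}\frac{\sinh\kappa(\nu+\rho,\al)}{\sinh\kappa(\rho,\al)} .
\end{equation}
Note that $d_I=d$. For $\la\in\Lambda_+$ we realize $W^S_\la$ as the span of the weight spaces of $H_\la$ with weights in $\la+\sum_{i\in S}\Z\al_i$.

By \cite{PRV}, the multiplicity of $W^S_{\nu+\beta}$ in $V\ot W^S_\nu$ is the dimension of the space of vectors of weight $\beta$ in $V$ that are killed by $E_i^{\nu_i+1}$ for all $i\in S$. This gives the first of two standard facts.
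\begin{description}
\item[Stability.] Let $S\subset S'$ and let $V$ be a finite dimensional representation of $\bL_{S'}$. If $\nu$ is $S'$-dominant and the $\nu_i$ with $i\in S'\setminus S$ are large in terms of $V$, then $V\ot W^{S'}_\nu$ and $V\ot W^S_\nu$ have the same highest weights, with the same multiplicities.
\item[Cyclicity.] The tensor product of two simple modules is generated by the tensor product of a highest and a lowest weight vector, in either order.
\end{description}

\section{The Poisson boundary is the weak closure of the Martin boundary}

In this section $\cG$ is an arbitrary compact quantum group. Cut down $\ell^\infty(\cGh)$ to the support of $\psi_\mu$, and let $(\cM,\psi^\infty)$ be the infinite tensor product of copies of this von Neumann algebra with the state $\psi_\mu$. The state $\psi^\infty$ is faithful.

The iterated comultiplications define normal $^*$-homomorphisms $j_n$ from $\ell^\infty(\cGh)$ into the first $n$ factors of $\cM$. If $\mathsf E_n$ is the conditional expectation onto these factors, then
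\begin{equation}\label{eq.jn}
\mathsf E_n\circ j_{n+l}=j_n\circ P_\mu^l,\qquad \psi^\infty\circ j_n=\sum_x\mu^{*n}(x)\psi_x .
\end{equation}
We call $b\in\ell^\infty(\cGh)$ \emph{regular} if $j_\infty(b)=\lim_nj_n(b)$ exists $^*$-strongly. The regular elements form a \cst-algebra, on which $j_\infty$ is a $^*$-homomorphism. By \cite{Iz}, harmonic elements are regular, and $j_\infty$ is a state preserving isomorphism of $\hon$ onto a von Neumann subalgebra of $\cM$.

The first two parts of the next theorem are the conjecture of \cite{NT2}.

\begin{theorem}\label{thm.conv}
Let $\mu$ be a generating transient probability measure on $\Irred(\cG)$.
\begin{enumerate}
\item Every $b\in\At$ is regular, and $\Pi(b)=\lim_nP_\mu^n(b)$ exists $\sigma$-weakly.
\item $\hat\epsilon(\Pi(K(a))\cdot f)=\hat h(af)$ for all $a\in c_c(\cGh)$ and $f\in\hon$.
\item $\Pi$ defines a $^*$-homomorphism $A_\mu\to\hon$ with $\sigma$-weakly dense image, which intertwines the actions of $\cG$ and of $\cGh$.
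\end{enumerate}
Hence $\hon$ is the von Neumann algebra generated by $A_\mu$ in the GNS-representation of the state $\omega_\mu=\hat\epsilon\circ\Pi$.
\end{theorem}

The proof uses a lemma on classical Markov chains. Suppose we are given finite dimensional Hilbert spaces $\mathcal H_x$, contractions $R_{xy}:\mathcal H_y\to\mathcal H_x$ and vectors $k(x)\in\mathcal H_x$, indexed by a countable set. For a path $(y_n)$ and $n\le l$, put $R_{n,l}=R_{y_ny_{n+1}}\cdots R_{y_{l-1}y_l}$. Define isometries $V_n:\mathcal H_{y_n}\to\bigoplus_{l\le n}\mathcal H_{y_l}$ by $V_0=1$ and
\[V_n\xi=V_{n-1}R_{n-1,n}\xi\ \oplus\ (1-R_{n-1,n}^*R_{n-1,n})^{1/2}\xi .\]
Then $V_n^*V_l=R_{n,l}$. So the vectors $v_n=V_nk(y_n)$ satisfy
\begin{equation}\label{eq.dist}
\|v_n-v_l\|^2=\|k(y_n)\|^2+\|k(y_l)\|^2-2\operatorname{Re}\langle k(y_n),R_{n,l}k(y_l)\rangle .
\end{equation}
This distance only depends on the path between times $n$ and $l$. It does not change if we reverse the path and replace the contractions by their adjoints.

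The \emph{number of $\theta$-jumps} in a time interval is the supremum of the $j$ for which the interval contains times $n_1<l_1\le n_2<\dots<l_j$ with $\|v_{n_i}-v_{l_i}\|>\theta$ for all $i$.

\begin{lemma}\label{lem.jumps}
Let $(y_n)$ be a Markov chain with transition probabilities $r(x,y)$, possibly with killing, and let $F$ be a set of states. Suppose that $\|k(x)\|\le C$ for all $x$, and that for $x\notin F$,
\[\sum_yr(x,y)=1,\qquad k(x)=\sum_yr(x,y)R_{xy}k(y).\]
Then the expected number of $2\theta$-jumps up to the first visit to $F$ is at most $C^2/\theta^2$.
\end{lemma}

\begin{proof}
Make the points of $F$ absorbing, with $R_{xx}=1$. For bounded stopping times $\sigma\le\tau$, optional stopping shows that $R_{\sigma,\tau}k(y_\tau)$ has conditional expectation $k(y_\sigma)$ at time $\sigma$. By \eqref{eq.dist},
\[\E\|v_\tau-v_\sigma\|^2=\E\|k(y_\tau)\|^2-\E\|k(y_\sigma)\|^2 .\]
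Let $\tau_0=0$ and let $\tau_{i+1}$ be the first $n>\tau_i$ with $\|v_n-v_{\tau_i}\|>\theta$. Apply the formula to the times $\min(\tau_i,N)$, sum over $i$ and let $N\to\infty$. We find that the expected number of $i\ge1$ with $\tau_i<\infty$ is at most $C^2/\theta^2$. If $\|v_n-v_l\|>2\theta$, the triangle inequality shows that $(n,l]$ contains some $\tau_i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm.conv}]
Let $\mathcal H_x$ be $\cL(H_x)$ with inner product $\psi_x(a^*b)$. When $p(x,y)>0$, define $T_{xy}:\mathcal H_y\to\mathcal H_x$ by $P_\mu(b)(x)=p(x,y)T_{xy}b$. Otherwise put $T_{xy}=0$. In the first case $T_{xy}$ is unital completely positive and $\psi_xT_{xy}=\psi_y$, so it is a contraction. By \eqref{eq.dual},
\begin{equation}\label{eq.adj}
d(y)^2P_{\omu}(b)(y)=d(x)^2p(x,y)T_{xy}^*b\qquad\text{for } b\in\cL(H_x).
\end{equation}
Let $(x_n)$ be the chain with transition probabilities $p(x,y)$, started at $\veps$.

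\emph{Part 1.} Fix $a\in c_c(\cGh)$ and put $k=K(a)$. Form $v_n=V_nk(x_n)$, using the contractions $T_{xy}$. By \eqref{eq.jn} and \eqref{eq.dist},
\begin{equation}\label{eq.L2}
\psi^\infty\bigl(|j_n(k)-j_l(k)|^2\bigr)=\E\|v_n-v_l\|^2 .
\end{equation}
We show that $(v_n)$ converges almost surely.

Let $F$ be a finite set containing $\veps$ and the support of $a$. Put $r(y,x)=m(x)p(x,y)/m(y)$. Then $\sum_xr(y,x)$ equals $1$ for $y\ne\veps$ and $1-1/m(\veps)$ for $y=\veps$. The identity $gk=a+P_{\omu}(gk)$ and \eqref{eq.adj} give
\[k(y)=\sum_xr(y,x)T_{xy}^*k(x)\qquad\text{for }y\notin F.\]

For a finite set $F'\supset F$, let $L_{F'}$ be the time of the last visit to $F'$. It is almost surely finite, by transience. Let $w(x)$ be the probability of never returning to $F'$ from $x\in F'$, and put $w=0$ outside $F'$. The probability that $L_{F'}=n$ and that the path starts with $\veps=x_0,\dots,x_n$ is
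\[p(x_0,x_1)\cdots p(x_{n-1},x_n)w(x_n)=m(x_n)w(x_n)\,r(x_n,x_{n-1})\cdots r(x_1,x_0)\,\frac1{m(\veps)} .\]
So the path read backwards from $L_{F'}$ is the Markov chain with initial distribution $mw$ and transition probabilities $r$. Its first visit to $F$ is the last visit of $(x_n)$ to $F$.

By lemma \ref{lem.jumps}, the expected number of $2\theta$-jumps of $(v_n)$ in $[L_F,L_{F'}]$ is at most $\|k\|^2/\theta^2$. When $F'$ increases to $\Irred(\cG)$, $L_{F'}$ increases to infinity. So almost surely $(v_n)$ has finitely many $2\theta$-jumps for every $\theta>0$, and hence converges.

By \eqref{eq.L2} and dominated convergence, $j_n(k)$ converges strongly. Since $k^*=K(a^*)$, the element $k$ is regular. By transience, $j_\infty$ exists and vanishes on $c_0(\cGh)$. So every element of $\At$ is regular.

If $b$ is regular, then $j_n(P_\mu^lb)\to\mathsf E_nj_\infty(b)$ as $l\to\infty$. Since $\mu$ is generating, each $\cL(H_x)$ is mapped faithfully by some $j_n$. So $P_\mu^l(b)$ converges in every block, to a harmonic element $\Pi(b)$ with $j_\infty(\Pi(b))=j_\infty(b)$. In particular $\Pi$ is a $^*$-homomorphism.

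\emph{Part 2.} Lemma \ref{lem.jumps}, with $F=\emptyset$, shows that $V_nf(x_n)$ converges almost surely. Hence so does the bounded sequence
\[\psi_{x_n}(kf)=\langle V_nk^*(x_n),V_nf(x_n)\rangle .\]
The expectation of its limit is $\psi^\infty(j_\infty(k)j_\infty(f))=\hat\epsilon(\Pi(k)\cdot f)$. We can compute the same limit along the times $L=L_{F'}$. By \eqref{eq.dual},
\[\E\,\psi_{x_L}(kf)=\sum_xm(x)w(x)\psi_x(kf)=\hat h(G_{\omu}(a)wf)=\hat h(a\,G_\mu(wf)).\]
For the chain started at $x\in F'$, the Markov property gives
\[G_\mu(wf)(x)=\sum_n\E\bigl[w(x_n)T_{0,n}f(x_n)\bigr]=\E\bigl[T_{0,L}f(x_L)\bigr].\]
The sequence $T_{0,n}f(x_n)$ is a bounded martingale in $\mathcal H_x$ with mean $f(x)$. So the last expression tends to $f(x)$ as $F'$ increases. Since $a$ has finite support, part 2 follows.

\emph{Part 3.} The map $\Pi$ is equivariant because $P_\mu$ is. Let $\cM_0$ be the weak closure of $j_\infty(\At)$. The modular group of $\psi^\infty$ sends $j_n(b)$ to $j_n(Q^{it}bQ^{-it})$, and conjugation by $Q^{it}$ commutes with $K$. So $\cM_0$ is invariant under the modular group. By Takesaki's theorem, it is the range of a $\psi^\infty$-preserving conditional expectation $\mathsf E$.

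For $f\in\hon$, write $j_\infty(f)-\mathsf Ej_\infty(f)=j_\infty(f')$ with $f'\in\hon$. By part 2,
\[\hat h(af')=\psi^\infty(j_\infty(K(a))j_\infty(f'))=0\]
for all $a\in c_c(\cGh)$. So $f'=0$ and $j_\infty(f)\in\cM_0$.
\end{proof}

\begin{remark}
The map $\Psi$ of theorem \ref{thm.DV} intertwines the Markov operators, hence also $\Pi$ and $\Pi\ot\id$. So the isomorphism of Poisson boundaries in that theorem is the unique normal extension of the isomorphism of Martin boundaries.
\end{remark}

\section{A compactification of the dual of $\Gq$}

We now construct a candidate for the Martin compactification. It does not involve a measure.

\subsection{Construction of the compactification}

\begin{definition}
Let $\overline\Lambda_+$ be the closure of $\Lambda_+$ in $\{0,1,\dots,\infty\}^I\times\mathfrak a$ under the embedding $\la\mapsto((\la_i)_i,\la/(1+|\la|))$. Put $\partial\Lambda_+=\overline\Lambda_+\setminus\Lambda_+$. For $z=(n,u)\in\partial\Lambda_+$, put $S(z)=\{i\mid n_i<\infty\}$.
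\end{definition}

Here $u$ is a dominant unit vector, orthogonal to $\al_i$ for $i\in S(z)$. If $\sG$ is simply connected, every pair $(n,u)$ with this property occurs.

Fix $z\in\partial\Lambda_+$, and write $S=S(z)$, $\bL=\bL_S$ and $r=r_S$. All $\la\in\Lambda_+$ close to $z$ have $\la_i=n_i$ for $i\in S$. The corresponding $W^S_\la$ differ by tensoring on the right with one-dimensional representations of $\bL$, and we identify them with one Hilbert space $W_z$. The adjoint action $\Ad_z$ of $\bL$ on $\cL(W_z)$ does not depend on $\la$. Neither do the algebras $\End_{\bL}(V\ot W_z)$. Let $e_\la$ be the projection of $H_\la$ onto $W_z$.

Define the induced algebra
\[\cN_z=\{y\in\cL(W_z)\ot\cC(\Gq)\mid(\Ad_z\ot\id)(y)=(\id\ot(r\ot\id)\de)(y)\},\]
with the action $\id\ot\de$, and let $N_z$ be its closure. If $S=\emptyset$, then $N_z=C(\T\backslash\Gq)$. In general, let $U$ be the representation of $\bL$ on $W_z$. Then
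\[y\mapsto(\id\ot h_{\bL}\ot\id)\bigl(U_{12}^*(\id\ot(r\ot\id)\de)(y)U_{12}\bigr)\]
is a conditional expectation of $\cL(W_z)\ot C(\Gq)$ onto $N_z$. So $N_z$ is nuclear.

For $\la$ close to $z$ we have equivariant unital completely positive maps
\[\sigma_\la:\ell^\infty(\widehat\sG_q)\to\cN_z,\qquad\sigma_\la(a)=(e_\la\ot1)\Ad(a)(\la)(e_\la\ot1).\]
Let $\cR$ be the norm closure of the spectral subalgebra of $\ell^\infty(\widehat\sG_q)$ for $\Ad$.

\begin{definition}
We denote by $\cE$ the set of $a\in\cR$ such that
\[\pi_z(a)=\lim_{\la\to z}\sigma_\la(a)\in N_z\]
exists in norm for every $z\in\partial\Lambda_+$.
\end{definition}

Let $V$ be a finite dimensional unitary representation of $\Gq$. Denote by $\sP^\beta_\la$ the projection of $V\ot H_\la$ onto the isotypic component of highest weight $\la+\beta$. Denote by $\sP_z^\beta$ the projection of $V\ot W_z=V\ot W_\la^S$ onto the $\bL$-isotypic component of highest weight $\la+\beta$. The next lemma says that $\sP^\beta_z$ is the limit of $\sP^\beta_\la$.

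\begin{lemma}\label{lem.CG}
As $\la\to z$, we have $\|\sP_\la^\beta(1\ot e_\la)-\sP^\beta_z\|\to0$. Moreover $\|[T,1\ot e_\la]\|\to0$, uniformly over $T$ in the unit ball of $\End_{\Gq}(V\ot H_\la)$.
\end{lemma}

\begin{proof}
Let $f_\la$ be the projection of $V\ot H_\la$ onto the span of the subspaces $W^S_\nu\subset H_\nu$, over all irreducible subrepresentations $H_\nu$. It commutes with all intertwiners. On its range, $\sP^\beta_\la$ agrees with the $\bL$-isotypic projection of highest weight $\la+\beta$. The latter commutes with $1\ot e_\la$. So it suffices to prove that $\|f_\la-1\ot e_\la\|\to0$.

By stability, $f_\la$ and $1\ot e_\la$ have the same rank for $\la$ close to $z$. Therefore
\[\Tr((f_\la-1\ot e_\la)^2)=2\Tr((1\ot e_\la)(1-f_\la)).\]
Consider the positive functional $\Omega=\Tr((q^{-2\rho_S}\ot e_\la)\,\cdot)$. Since $q^{-2\rho_S}$ is a fixed positive invertible operator on $V$, it is enough to show that $\Omega(1-f_\la)\to0$. Put
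\[Z=(q^{-2\rho^S}\ot q^{-2\rho^S})\sum_\beta q^{2(\rho^S,\la+\beta)}\sP^\beta_\la .\]
On a vector of weight $\gamma$ in a copy of $H_\nu$, the operator $Z$ acts as $q^{2(\rho^S,\nu-\gamma)}$. This number is $1$ on the range of $f_\la$. On the orthogonal complement it is at most $\theta=\max_{i\notin S}q^{2(\rho^S,\al_i)}<1$. Hence
\[(1-\theta)\,\Omega(1-f_\la)\le\Omega(1)-\Omega(Z).\]

The operator $q^{-2\rho^S}$ is the scalar $q^{-2(\rho^S,\la)}$ on $W^S_\la$, and $q^{-2\rho_S}q^{-2\rho^S}=Q^{-1}$. So \eqref{eq.ptrace} gives
\[\Omega(Z)=\dim W_z\sum_\beta\mult(\la+\beta,V\ot H_\la)\,q^{2(\rho^S,\beta)}\frac{d(\la+\beta)}{d(\la)} .\]
We have $(\la,\al)\to\infty$ for $\al\in\Phi^+\setminus\Phi_S^+$, and these roots add up to $2\rho^S$. By \eqref{eq.weyl},
\begin{equation}\label{eq.dlimit}
\frac{d(\la+\beta)}{d(\la)}\longrightarrow q^{-2(\rho^S,\beta)}\,\frac{d_S(\la+\beta)}{d_S(\la)},
\end{equation}
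where the right hand side does not depend on $\la$ close to $z$. By stability and the multiplicativity of $d_S$, we conclude that $\Omega(Z)\to\dim W_z\Tr_V(q^{-2\rho_S})=\Omega(1)$.
\end{proof}

\begin{proposition}\label{prop.E}
The set $\cE$ is a unital \cst-algebra containing $c_0(\widehat\sG_q)$. Its intersection with the center of $\ell^\infty(\widehat\sG_q)$ is $C(\overline\Lambda_+)$. Every $\pi_z$ is a $^*$-homomorphism, and
\begin{equation}\label{eq.norm}
\lim_{\la\to z}\|a(\la)\|=\|\pi_z(a)\|\qquad\text{for }a\in\cE.
\end{equation}
\end{proposition}

\begin{proof}
Suppose $\Ad(a_j)=\sum_ia_i\ot U^s_{ij}$, in an orthonormal basis $(\zeta_j)$ of $H_s$. Then $\sum_j\zeta_j^*\ot a_j(\la)$ is an intertwiner $H_s\ot H_\la\to H_\la$, which is a corner of an intertwiner of $(H_s\oplus\C)\ot H_\la$. So the slices of bounded families $T=(T_\la)$ with $T_\la\in\End_{\Gq}(V\ot H_\la)$ span a dense subspace of $\cR$. For such a family,
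\begin{equation}\label{eq.slice}
(\id\ot\Ad)(T)=(U^V_{13})^*T_{12}U^V_{13}.
\end{equation}
Lemma \ref{lem.CG} now shows that $\|[\Ad(a)(\la),e_\la\ot1]\|\to0$ for every $a\in\cR$. Hence $\sigma_\la(ab)-\sigma_\la(a)\sigma_\la(b)\to0$ for $a,b\in\cR$. So $\cE$ is a \cst-algebra and $\pi_z$ is a $^*$-homomorphism. For central $a$ we have $\sigma_\la(a)=a(\la)1$, which gives the statement about the center.

We claim that $\pi_z(a)=0$ implies $\|a(\la)\|\to0$. Note first that
\[\psi_\la(a^*a)1=(\id\ot h)\sigma_\la(a^*a)\to0 .\]
Suppose $\|a(\la)\|\ge c>0$ along a sequence tending to $z$. Choose states on the blocks $\cL(H_\la)$ with value $\|a(\la)\|^2$ at $a^*a$. Let $\omega\in\cR^*$ be a weak$^*$ cluster point of these states. The element $b=(\omega\ot\id)\Ad(a^*a)$ of $C(\Gq)$ is positive, and $h(b)=0$. So $b=0$, and $\omega(a^*a)=\epsilon(b)=0$. This is a contradiction.

Along any sequence tending to $z$, the \cst-seminorm $\limsup\|a(\la)\|$ on $\cE$ dominates $\|\pi_z(a)\|$. By the claim, the two seminorms have the same kernel. So they are equal, and \eqref{eq.norm} follows.
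\end{proof}

\subsection{Generators of the fibres}

For $s\in\Lambda_+$, write $\mathsf C_s$ for the projection $\sP^\beta_z$ with $V=H_s$ and $\beta=s$. Its range is the $\bL$-subrepresentation generated by $\xi_s\ot\xi_\la$. By lemma \ref{lem.CG} and \eqref{eq.slice}, the slices of $(U^s_{13})^*(\mathsf C_s)_{12}U^s_{13}$ lie in $\cN_z$.

\begin{lemma}\label{lem.gen}
The slices of the elements $(U^s_{13})^*(\mathsf C_s)_{12}U^s_{13}$, $s\in\Lambda_+$, generate $\cN_z$ as a $^*$-algebra.
\end{lemma}

\begin{proof}
Let $\cN'$ be the $^*$-algebra they generate. It is invariant under $\id\ot\de$.

We first show that $\cN'$ contains $1\ot\cC(\bL\backslash\Gq)$; compare \cite{St}. Take $s$ with $s_i=0$ for $i\in S$. Then $\mathsf C_s=\xi_s\xi_s^*\ot1$. The slices are spanned by the elements $1\ot u_j^*u_l$, where $u_j$ runs through the row of $U^s$ corresponding to $\xi_s$. By cyclicity, the $u_j^*u_l$ are linearly independent. So they span a copy of $\overline s\ot s$ in $\cC(\bL\backslash\Gq)$.

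The multiplicity of a given $\nu\in\Lambda_+$ in this copy is $\mult(s,\nu\ot s)$. Let the $s_i$ with $i\notin S$ be large. By stability, this multiplicity is the dimension of the space of $\bL$-invariant vectors in $H_\nu$, because $W^S_s$ is one-dimensional. That is the full multiplicity of $\nu$ in $\cC(\bL\backslash\Gq)$, which proves the first assertion.

Next we show that $\ev=\id\ot\epsilon$ maps $\cN'$ onto $\cL(W_z)$. For $y\in\cN_z$ we have $\Ad_z(\ev y)=(\ev\ot r)(\id\ot\de)(y)$. So $\ev(\cN')$ is an $\Ad_z$-invariant unital $^*$-algebra. Take $s$ with all $s_i>0$. Then $\ev(\cN')$ contains the positive contraction $(\xi_s^*\ot1)\mathsf C_s(\xi_s\ot1)$. Hence it contains the projection onto
\[Y=\{w\in W_z\mid\mathsf C_s(\xi_s\ot w)=\xi_s\ot w\}.\]
This space is invariant under $\T$ and under the $E_i$ with $i\in S$.

If $Y\ne\C\xi_\la$, then by applying the $E_i$ we find a nonzero $w\in Y$ of weight $\la-\al_i$, for some $i\in S$. Then $\xi_s\ot w$ is a multiple of $F_i(\xi_s\ot\xi_\la)$. This is impossible, because $F_i\xi_s\ne0$. So $\xi_\la\xi_\la^*\in\ev(\cN')$, and cyclicity gives $\ev(\cN')=\cL(W_z)$.

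We finish with an argument that goes back to \cite{Ta}. We use Sweedler notation and write $\mathcal S$ for antipodes. For $y\in\cN'$ we have $y_{(0)}(1\ot\mathcal S(y_{(1)}))=\ev(y)\ot1$. It follows that $\cL(W_z)\ot\cC(\Gq)$ is spanned by the products $y(1\ot b)$ with $y\in\cN'$ and $b\in\cC(\Gq)$.

Writing $\Ad_z(c)=c_{(0)}\ot c_{(1)}$, define a linear map on $\cL(W_z)\ot\cC(\Gq)$ by
\[\Theta(c\ot b)=c_{(0)}\ot h_{\bL}\bigl(\mathcal S(c_{(1)})r(b_{(1)})\bigr)b_{(2)} .\]
The relation defining $\cN_z$ and the antipode identity give
\[\Theta(y(1\ot b))=y\bigl(1\ot(h_{\bL}r\ot\id)\de(b)\bigr)\qquad\text{for }y\in\cN_z .\]
Since $(h_{\bL}r\ot\id)\de(b)\in\cC(\bL\backslash\Gq)$, the range of $\Theta$ lies in $\cN'$. Taking $b=1$, we see that $\Theta$ is the identity on $\cN_z$. So $\cN'=\cN_z$.
\end{proof}

\section{The Green function on the dominant weights}

We consider series $f=\sum_{\gamma\in\Lambda}f_\gamma e^\gamma$ with summable coefficients, and put $f(t)=\sum_\gamma f_\gamma e^{(t,\gamma)}$ for $t\in\mathfrak a$. If $f$ is invariant under the Weyl group of $\bL_S$, we write $[f]^S_\nu$ for the coefficient of $\chi^S_\nu$ in $f$. We omit $S$ when $S=I$. By Weyl's character formula,
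\begin{equation}\label{eq.coef}
[f]^S_\nu\ \text{ is the coefficient of $e^\nu$ in }\ f\prod_{\al\in\Phi_S^+}(1-e^{-\al}).
\end{equation}

Let $\mu$ be a generating probability measure on $\Lambda_+$, and put
\[M=\sum_s\frac{\mu(s)}{d(s)}\chi_s,\qquad\Gamma=\sum_{n\ge0}M^n,\qquad\Gamma_\la=[\Gamma]_\la .\]
We have $M(2\kappa\rho)=1$. Also $M(0)<1$, because $\dim H_s<d(s)$ for $s\neq0$. So $\Gamma$ is summable. Since $\mu^{*n}(\la)=d(\la)[M^n]_\la$, the measure $\mu$ is automatically transient, and
\begin{equation}\label{eq.g}
g(\la)=\Gamma_\la/d(\la).
\end{equation}

\begin{definition}\label{def.adm}
We call $\mu$ \emph{admissible} if it is generating and $M$ is finite on a neighborhood of $\{t\in\mathfrak a\mid M(t)\le1\}$. If $\sG$ has rank one, we only ask that $\mu$ is generating and $\sum_s\mu(s)|s|<\infty$.
\end{definition}

Every finitely supported generating measure is admissible.

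Suppose that $\mu$ is admissible and that the rank is at least two. The function $M$ is Weyl invariant and strictly convex, and it tends to infinity along every ray. So $\{M\le1\}$ is a compact strictly convex body with smooth boundary. For a unit vector $u$, let $t(u)$ be the point of this body where $(\cdot,u)$ is maximal. It is characterized by the conditions that $M(t)=1$ and that $\nabla M(t)$ is a positive multiple of $u$.

The map $u\mapsto t(u)$ is injective and commutes with the Weyl group. So $(t(u),\al_i)=0$ if and only if $(u,\al_i)=0$. Comparing $t(u)$ with its reflections, we also see that $t(u)$ is dominant when $u$ is. In rank one there is one dominant unit vector $u$, and we put $t(u)=2\kappa\rho$.

\begin{proposition}\label{prop.ratio}
Let $\mu$ be admissible, $z=(n,u)\in\partial\Lambda_+$, $S=S(z)$ and $t=t(u)$. Let $\beta\in\Lambda$ be such that $\la+\beta$ is $S$-dominant for $\la$ close to $z$. Then, as $\la\to z$,
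\[\frac{\Gamma_{\la+\beta}}{\Gamma_\la}\longrightarrow e^{-(t,\beta)}\,\frac{\dim W^S_{\la+\beta}}{\dim W^S_\la}.\]
The right hand side does not depend on $\la$ close to $z$.
\end{proposition}

\begin{proof}
Let $(\gamma_j)$ be the random walk on $\Lambda$ with step distribution $\gamma\mapsto M_\gamma e^{(t,\gamma)}$.

In rank one, $S=\emptyset$ and this walk has finite positive mean. The support of its steps generates $\Lambda\cong\Z$. By the renewal theorem \cite[XI.9]{Fe}, $[\Gamma]^\emptyset_\gamma e^{(t,\gamma)}$ has a positive limit as $\gamma\to+\infty$. By \eqref{eq.coef}, so has $\Gamma_\la e^{(t,\la)}$. This proves the result in rank one, and we now assume that the rank is at least two.

\emph{Step 1: a Harnack inequality.} We compare series through their coefficients in the $\chi_\la$. Since $\mu$ is generating and $M\Gamma\le\Gamma$, for each $s$ there is a constant $C_s$ with $\chi_s\Gamma\le C_s\Gamma$. Since $H_{\la+s}\subset H_s\ot H_\la$ and $H_\la\subset H_{\overline s}\ot H_{\la+s}$, the ratio $\Gamma_{\la+s}/\Gamma_\la$ is bounded above and below, uniformly in $\la$.

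The monoid $\Lambda_+$ is finitely generated. Moreover, for $\la,\la'\in\Lambda_+$ we can write $\la+s=\la'+s'$ with $s,s'\in\Lambda_+$ of norm $O(|\la-\la'|)$. So there is a constant $C$ with
\begin{equation}\label{eq.harnack}
|\log\Gamma_\la-\log\Gamma_{\la'}|\le C|\la-\la'| .
\end{equation}

In steps 2 and 3, limits are taken over $\la\in\Lambda_+$ with $|\la|\to\infty$ and $\la/|\la|\to u$.

\emph{Step 2: a lower bound.} We prove that
\begin{equation}\label{eq.lower}
\log\Gamma_\la\ge-(t,\la)-o(|\la|).
\end{equation}
The steps of $(\gamma_j)$ have exponential moments and mean $v=\nabla M(t)=|v|u$. The numbers $[M^j]_\nu\chi_\nu(t)$, $\nu\in\Lambda_+$, add up to $1$. Since $t$ is dominant,
\[[M^j]_\nu\chi_\nu(t)\le\dim H_\nu\,[M^j]_\nu e^{(t,\nu)}\le\dim H_\nu\,\operatorname{Prob}(\gamma_j=\nu).\]
Fix $\theta>0$. The dimension is a polynomial in $\nu$, and $\operatorname{Prob}(|\gamma_j-jv|>\theta j)$ decays exponentially. By the Cauchy--Schwarz inequality,
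\begin{equation}\label{eq.lln}
\sum_{|\nu-jv|>\theta j}[M^j]_\nu\chi_\nu(t)\longrightarrow0\qquad\text{as }j\to\infty .
\end{equation}
There are only polynomially many other $\nu$. So we can fix $j$ and $\nu$ with $|\nu-jv|\le\theta j$ and $[M^j]_\nu e^{(t,\nu)}\ge e^{-\theta j}$.

Since $H_{l\nu}\subset H_\nu^{\ot l}$, we have $\Gamma_{l\nu}\ge([M^j]_\nu)^l\ge e^{-\theta jl-(t,l\nu)}$. Take $l=\lfloor|\la|/(j|v|)\rfloor$. Then $|\la-l\nu|\le(\theta/|v|+o(1))|\la|$. By \eqref{eq.harnack},
\[\log\Gamma_\la+(t,\la)\ge-(C'\theta+o(1))|\la|,\]
with $C'$ independent of $\theta$. This proves \eqref{eq.lower}.

\emph{Step 3: a ratio limit.} Put $J=\{i\mid(u,\al_i)=0\}$, so that $S\subset J$. Write $R_J$ and $R_S$ for the linear spans of the characters of $\bL_J$ and $\bL_S$. We claim that
\begin{equation}\label{eq.bern}
[f\Gamma]^J_\la\big/[\Gamma]^J_\la\longrightarrow f(t)\qquad\text{for }f\in R_J .
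\end{equation}
Every irreducible character of $\bL_J$ occurs in some $M^l$. So it suffices to treat a positive multiple $f$ of such a character for which $M^l=f+f'$, where $f'$ is a nonnegative combination of characters of $\bL_J$. Note that $f(t)+f'(t)=1$.

For $0\le c<l$ and $0\le i\le j$, put
\[w(c,j,i)=\binom ji[M^cf^if'^{\,j-i}]^J_\la\ge0 .\]
The binomial theorem and the identity $\binom{j-1}{i-1}=\frac ij\binom ji$ give
\[[\Gamma]^J_\la=\sum w(c,j,i),\qquad[f\Gamma]_\la^J=\sum_{j\ge1}\frac ij\,w(c,j,i).\]
For every $y\in\mathfrak a$ we have $w(c,j,i)\le\binom jiM(y)^cf(y)^if'(y)^{j-i}e^{-(y,\la)}$.

First take $y=t+\delta'u$, with $\delta'>0$ so small that $M(y)<\infty$. Fix $\delta>0$ with $l\delta\log M(y)<\delta'/2$. The terms with $j<\delta|\la|$ have total weight at most
\[l(\delta|\la|+1)M(y)^{l(\delta|\la|+1)}e^{-\delta'(u,\la)}e^{-(t,\la)}.\]
Next take $y=t$ and any $\theta>0$. By Hoeffding's inequality, the terms with $j\ge\delta|\la|$ and $|i/j-f(t)|>\theta$ have total weight at most
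\[2l\,e^{-(t,\la)}\sum_{j\ge\delta|\la|}e^{-2\theta^2j}.\]
Both bounds are exponentially smaller than $e^{-(t,\la)}$. Since $[\Gamma]^J_\la\ge\Gamma_\la$, they are $o([\Gamma]^J_\la)$ by \eqref{eq.lower}. This proves \eqref{eq.bern}.

Apply \eqref{eq.bern} to $f=\prod_{\al\in\Phi^+\setminus\Phi_J^+}(1-e^{-\al})\in R_J$. By \eqref{eq.coef},
\begin{equation}\label{eq.compare}
\Gamma_\la\big/[\Gamma]_\la^J\longrightarrow\prod_{\al\in\Phi^+\setminus\Phi_J^+}(1-e^{-(t,\al)})>0 .
\end{equation}

\emph{Step 4: identification of the limit.} Take a sequence $\la^k\to z$, $k\ge0$, with $\la^k_i=n_i$ for all $i\in S$. By \eqref{eq.harnack}, we may pass to a subsequence such that
\[b(\chi^S_\nu)=\lim_k\Gamma_{\nu+\la^k-\la^0}\big/\Gamma_{\la^k}\]
exists for every $S$-dominant $\nu$. Extend $b$ linearly to $R_S$.

Let $V$ be a finite dimensional representation of $\bL_J$. By Frobenius reciprocity,
\[\sum_{\nu}\mult(W^J_{\nu},V\ot W^J_\la)\,[\Gamma]^J_{\nu}=[\chi_{\overline V}\Gamma]^J_\la ,\]
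and $\chi_{\overline V}(t)=\chi_V(-t)$. We apply \eqref{eq.bern} and \eqref{eq.compare} to the shifts of $(\la^k)$, which also have direction $u$. Together with stability, this gives
\begin{equation}\label{eq.eigen}
b(ff')=f(-t)\,b(f')\qquad\text{for }f\in R_J,\ f'\in R_S .
\end{equation}

Consider the cone of all functionals on $R_S$ that satisfy \eqref{eq.eigen} and are nonnegative on characters. Each $\chi^S_\nu$ is a summand of some $\chi_V$. So for $b'$ in the cone, both $b'(\chi^S_\nu\,\cdot)$ and $\chi_V(-t)b'-b'(\chi^S_\nu\,\cdot)$ belong to the cone. This has two consequences. The set of $b'$ with $b'(1)=1$ is a compact base of the cone, and every extreme point of this base is multiplicative.

An extreme point is therefore the evaluation at a point of the complexified torus. By \eqref{eq.eigen}, this point is conjugate to $e^{-t}$ under the Weyl group of $\bL_J$. That group fixes $t$, so the point is $e^{-t}$. By the Krein--Milman theorem, $b(\chi^S_\nu)$ is proportional to $\chi^S_\nu(-t)=e^{-(t,\nu)}\dim W^S_\nu$. Since $b(\chi^S_{\la^0})=1$, the proposition follows.
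\end{proof}

\section{The Martin boundary of quantum groups monoidally equivalent with $\Gq$}

\subsection{Identification of the Martin boundary}

Let $\cG$ be monoidally equivalent with $\Gq$. We use the notation of theorem \ref{thm.DV}, with $\cG_1=\Gq$ and $\cG_2=\cG$. For $z\in\partial\Lambda_+$, let $B_z$ be the closure in $\cL(W_z)\ot B$ of
\[\cB_z=\{y\in\cL(W_z)\ot\cB\mid(\Ad_z\ot\id)(y)=(\id\ot(r_{S(z)}\ot\id)\delta_1)(y)\}.\]
If $S(z)=\emptyset$, this is the homogeneous space $B^{\T}$ of the link algebra.

\begin{theorem}\label{thm.main}
Let $0<q<1$ and let $\mu$ be an admissible measure on $\Lambda_+$.
\begin{enumerate}
\item The Martin compactification of $\widehat\sG_q$ equals $\cE$, and every $\pi_z:\cE\to N_z$ is surjective.
\item For every $\cG$ monoidally equivalent with $\Gq$, the Martin compactification of $\cGh$ is isomorphic with $\cE\boxtimes B$. The Martin boundary is the section algebra of a continuous field of \cst-algebras over $\partial\Lambda_+$, with fibres $B_z$. The evaluation at $z$ is
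\[b\mapsto\lim_{\la\to z}(e_\la\ot1)X^\la(b(\la)\ot1)(X^\la)^*(e_\la\ot1).\]
It intertwines $\Ad$ with $\id\ot\delta_2$, and the fixed point algebra of the Martin boundary is $C(\partial\Lambda_+)$.
\end{enumerate}
In particular, the Martin compactification is the same for all admissible $\mu$.
\end{theorem}

\begin{proof}
We first show that $\At\subset\cE$. Fix $z=(n,u)$, and put $S=S(z)$ and $t=t(u)$. For $S$-dominant $\nu$, define
\[\eta_z(\nu)=e^{-(t+2\kappa\rho^S,\nu)}\,\frac{\dim W^S_\nu}{d_S(\nu)} .\]
By \eqref{eq.g}, \eqref{eq.dlimit} and proposition \ref{prop.ratio}, the ratio $g(\la+\beta)/g(\la)$ converges to $\eta_z(\la+\beta)/\eta_z(\la)$ as $\la\to z$. Again the limit does not depend on $\la$ close to $z$.

The elements \eqref{eq.Ds} are bounded families of intertwiners, namely
\[D_s(\la)=\sum_\beta\frac{g(\la+\beta)}{g(\la)}\,\sP^\beta_\la\in\End_{\Gq}(H_s\ot H_\la).\]
By lemma \ref{lem.CG} and \eqref{eq.slice}, their slices belong to $\cE$, and
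\begin{equation}\label{eq.kernel}
(\id\ot\pi_z)(D_s)=(U^s_{13})^*\Bigl(\sum_\beta\frac{\eta_z(\la+\beta)}{\eta_z(\la)}\,\sP_z^\beta\Bigr)_{12}U^s_{13}.
\end{equation}
So $\At\subset\cE$.

Next we show that $\pi_z(\At)=N_z$. We claim that the smallest eigenvalue in \eqref{eq.kernel} occurs exactly for $\beta=s$. Every $\beta$ that occurs is a weight of $H_s$, so $s-\beta$ is a sum of simple roots. It is therefore enough to show that $-\log\eta_z$ has a positive derivative in each direction $\al_j$ on the real $S$-dominant cone.

By \eqref{eq.weyl} and Weyl's dimension formula, this derivative at $\nu$ is
\[(t+2\kappa\rho^S,\al_j)+\kappa\sum_{\al\in\Phi_S^+}(\al,\al_j)\,\ell\bigl(\kappa(\nu+\rho,\al)\bigr),\qquad\ell(y)=\coth y-\frac1y .\]
The function $\ell$ is increasing on $(0,\infty)$, with values in $(0,1)$.
\begin{itemize}
\item If $j\notin S$, all $(\al,\al_j)$ are nonpositive. So the derivative is at least $(t,\al_j)+2\kappa(\rho,\al_j)>0$.
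\item If $j\in S$, the first term vanishes and the root $\al=\al_j$ contributes a positive amount. The other roots with $(\al,\al_j)\neq0$ come in pairs $\al,\al'$, exchanged by the reflection in $\al_j$, with $(\al,\al_j)>0$. Each pair contributes a positive amount, because $(\nu+\rho,\al)>(\nu+\rho,\al')$.
\end{itemize}
This proves the claim. Hence $(U^s_{13})^*(\mathsf C_s)_{12}U^s_{13}$ is a polynomial in \eqref{eq.kernel}, and lemma \ref{lem.gen} gives $\pi_z(\At)=N_z$.

We now show that $\At$ contains $C(\overline\Lambda_+)$. By the Stone--Weierstrass theorem, and since $c_0(\widehat\sG_q)\subset\At$, it suffices to separate boundary points by central elements of $\At$. For a polynomial $F$, the element $(\varphi_s\ot\id)(F(D_s))$ of $\At$ is central. By \eqref{eq.ptrace}, its value at $z$ is $\int F\,d\theta_{s,z}$, where $\theta_{s,z}$ is a finitely supported probability measure on the spectrum of \eqref{eq.kernel}.

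By the claim, the leftmost atom of $\theta_{s,z}$ is at $\eta_z(\la+s)/\eta_z(\la)$. Its mass is
\[\lim_{\la\to z}\frac{d(\la+s)}{d(s)d(\la)}=\frac{q^{-2(\rho,s)}}{d(s)}\prod_{\al\in\Phi^+}\frac{1-q^{2(s,\al)}c_\al}{1-c_\al},\qquad c_\al=\lim_{\la\to z}q^{2(\la+\rho,\al)} .\]
So the measures $\theta_{s,z}$ determine the last product for every $s\in\Lambda_+$. Compare its limit when all $s_j\to\infty$ with its limit when $s_i=0$ and $s_j\to\infty$ for $j\neq i$. The quotient is $1-c_{\al_i}$, which determines $n_i$. Once $n$ is known, the positions of the leftmost atoms determine all $(t,s)$. They thus determine $t$, and hence $u$. So the boundary points are separated.

Let $a\in\cE$ and $\theta>0$. For each $z\in\partial\Lambda_+$, choose $b_z\in\At$ with $\pi_z(b_z)=\pi_z(a)$. By \eqref{eq.norm}, $\|a(\la)-b_z(\la)\|<\theta$ for $\la$ in a neighborhood of $z$. At the isolated points $\la\in\Lambda_+$ we use $ap_\la\in\At$ instead. A finite partition of unity in $C(\overline\Lambda_+)\subset\At$ gives an element of $\At$ within distance $\theta$ of $a$. So $\At=\cE$, and part 1 is proved.

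We turn to part 2. By theorem \ref{thm.DV}, $\Psi$ identifies $\At(\cGh)$ with $\cE\boxtimes B$. We first check that
\begin{equation}\label{eq.normB}
\lim_{\la\to z}\|y(\la)\|=\|(\pi_z\ot\id)(y)\|\qquad\text{for }y\in\cE\ot B.
\end{equation}
Take a sequence tending to $z$. By \eqref{eq.norm}, the \cst-seminorm $\limsup\|y(\la)\|$ on $\cE\otalg B$ factors through $N_z\otalg B$. Since $N_z$ is nuclear, it is at most $\|(\pi_z\ot\id)(y)\|$. Conversely, $\|(\pi_z\ot\id)(y)\|\le\liminf\|y(\la)\|$, because the maps $\sigma_\la\ot\id$ are contractive. This proves \eqref{eq.normB}.

For $y=\Psi(b)$ we have
\[(\sigma_\la\ot\id)(y)=(\id\ot\delta_1)\bigl((e_\la\ot1)y(\la)(e_\la\ot1)\bigr).\]
Since $\id\ot\delta_1$ is isometric, the limit in the theorem exists. It defines an equivariant $^*$-homomorphism, which $\id\ot\delta_1$ carries to $(\pi_z\ot\id)\Psi$.

The map $\pi_z$ is equivariant and surjective, so it has an equivariant linear section on $\cN_z$. Hence $\pi_z\ot\id$ maps $\cE\boxtimes B$ onto $N_z\boxtimes B$. Moreover, $\id\ot\delta_1$ is an isomorphism of $B_z$ onto $N_z\boxtimes B$, with inverse $\id\ot\epsilon\ot\id$ on the algebraic level. So the evaluation at $z$ has image $B_z$.

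Finally, $\Psi(c)=c\ot1$ for central $c$. So the fixed points in $\At(\cGh)$ form $C(\overline\Lambda_+)$. Those in $A_\mu$ are the images of these under the quotient map, as one sees by applying $(\id\ot h)\Ad$. By \eqref{eq.normB}, $\la\mapsto\|b(\la)\|$ extends continuously to $\overline\Lambda_+$. Its boundary values are the norms of the evaluations, and they all vanish exactly when $b\in c_0(\cGh)$. This is the continuous field property.
\end{proof}

\begin{remark}
Theorems \ref{thm.conv} and \ref{thm.main} locate the Poisson boundary inside the Martin boundary. Let $u_0$ be the direction with $t(u_0)=2\kappa\rho$. It lies on no wall. By \eqref{eq.lln}, or trivially in rank one, $\mu^{*n}$ converges to the point mass at $z_0=((\infty)_i,u_0)$. So $\omega_\mu$ is the invariant state of the single fibre $B_{z_0}=B^{\T}$, and $\hon$ is the weak closure of $B^\T$. For admissible $\mu$ this recovers the identification of \cite[Theorem 9.3]{DV} for $q$-deformations.
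\end{remark}

\subsection{Examples}

\subsubsection*{Quantum groups with the fusion rules of $\SU(n)$}

By \cite{KW,J2,NY1}, every compact quantum group with the fusion rules of $\SU(n)$ is monoidally equivalent with some $\SU_q^\tau(n)$, $0<q\le1$. So theorem \ref{thm.main} covers all of them for which the fundamental representation has quantum dimension greater than $n$.

For $\SU_q(3)$, the space $\partial\Lambda_+$ consists of a closed arc and two sequences of isolated points, one converging to each endpoint. Over the arc, the fibre is $C(\T\backslash\SU_q(3))$. Over the isolated point with finite coordinate $k$, it is the endomorphism algebra of a homogeneous vector bundle of rank $k+1$ on a quantum projective plane.

\subsubsection*{Rank one}

Here $\partial\Lambda_+$ is one point and $A_\mu\cong B^\T$. For $\sG=\SU(2)$ this is \cite[Theorem 10.2]{DV}. For $\sG=\SO(3)$ it applies to the quantum automorphism groups $A_{aut}(D,\omega)$ of $\delta$-forms with $\delta>2$, which are monoidally equivalent with $\SO_q(3)$ by \cite{DV,So}.

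\subsection{The moment condition cannot be omitted}

In rank one, theorem \ref{thm.main} says that the action of $\cG$ on $A_\mu$ is ergodic. This can fail for a measure with heavy tails. Similar effects for isotropic random walks on trees were studied in \cite{CS}.

\begin{proposition}\label{prop.counter}
For every $0<q<1$ there is a generating measure $\mu$ on $\Irred(\SU_q(2))$ such that the action of $\SU_q(2)$ on $A_\mu$ is not ergodic.
\end{proposition}

\begin{proof}
Identify $\Lambda$ with $\Z$, view series as Laurent series, and let $\|\cdot\|$ be the $\ell^1$-norm of the coefficients. Put $\mu=\sum_{k\ge1}2^{-k}\delta_{s_k}$, with $1=s_1<s_2<\cdots$ to be chosen. Write
\[f_k=\frac{2^{-k}}{d(s_k)}\chi_{s_k},\qquad\Gamma^{(k)}=\Bigl(1-\sum_{l<k}f_l\Bigr)^{-1}.\]
The Laurent polynomial $\sum_{l<k}f_l$ has value less than $1$ at $q^{-1}$. So $\Gamma^{(k)}$ is finite at some point larger than $q^{-1}$, whereas $d(s)$ has order $q^{-s}$. For $k\ge2$ we can therefore choose $s_k$ inductively, so large that
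\[\|f_k\|\le\frac{\|f_{k-1}\|}k\qquad\text{and}\qquad[\Gamma^{(k)}]_{s_k+j}\le\frac{2^{-k}}{k\,d(s_k)}\quad\text{for }|j|\le1 .\]

The difference $\Gamma-\Gamma^{(k)}-(\Gamma^{(k)})^2f_k$ is a nonnegative combination of characters. Since $\|M\|<1$, its norm is
\[O\Bigl(\|f_k\|^2+\sum_{l>k}\|f_l\|\Bigr)=o(\|f_k\|).\]
As $\|\chi_s\|=s+1$, its coefficient at $\chi_{s_k+j}$ is $o(2^{-k}/d(s_k))$.

Let $c_k(j)$ and $c(j)$ be the Laurent coefficients of $(\Gamma^{(k)})^2$ and $\Gamma^2$. Then $c_k\to c$ in $\ell^1$. By \eqref{eq.coef}, $[(\Gamma^{(k)})^2\chi_s]_{s+j}=c_k(j)-c_k(2s+j+2)$. Altogether,
\[2^kd(s_k)\,\Gamma_{s_k+j}\longrightarrow c(j)\qquad\text{for }|j|\le1 .\]
The function $\Gamma^2$ is strictly positive on the unit circle, so $c(0)>0$ and $c(\pm1)\le c(0)$.

Consider the central element $b=(\varphi_1\ot\id)(D_1)=K(p_1/d(1)^2)$. By \eqref{eq.ptrace} and \eqref{eq.g}, for $\la\ge1$,
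\[b(\la)=\frac{\Gamma_{\la+1}+\Gamma_{\la-1}}{d(1)\Gamma_\la}.\]
Hence $\lim_kb(s_k)\le2/d(1)<1$. On the other hand, $\omega_\mu(b)=\hat h(p_1)/d(1)^2=1$ by theorem \ref{thm.conv}. So the image of $b$ in $A_\mu$ is a fixed point that is not scalar.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BC} S. Baaj and J. Crespo, \'Equivalence mono\"\i dale de groupes quantiques et K-th\'eorie bivariante. arXiv:1507.06808.
\bibitem{BGN} S. Bhattacharjee, O. Giselsson and S. Neshveyev, Cartan subproduct systems. arXiv:2512.17690.
\bibitem{Bi} Ph. Biane, \'Equation de Choquet--Deny sur le dual d'un groupe compact. \emph{Probab. Theory Related Fields} 94 (1992).
\bibitem{BDV} J. Bichon, A. De Rijdt and S. Vaes, Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups. \emph{Comm. Math. Phys.} 262 (2006).
\bibitem{CS} D. Cartwright and S. Sawyer, The Martin boundary for general isotropic random walks in a tree. \emph{J. Theoret. Probab.} 4 (1991).
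\bibitem{Co} B. Collins, Martin boundary theory of some quantum random walks. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).
\bibitem{DV} A. De Rijdt and N. Vander Vennet, Actions of monoidally equivalent compact quantum groups and applications to probabilistic boundaries. \emph{Ann. Inst. Fourier} 60 (2010). arXiv:math/0611175.
\bibitem{Fe} W. Feller, \emph{An introduction to probability theory and its applications II}, 2nd ed. Wiley, 1971.
\bibitem{FM} R. Foley and D. McDonald, Bridges and networks: exact asymptotics. \emph{Ann. Appl. Probab.} 15 (2005).
\bibitem{GJT} Y. Guivarc'h, L. Ji and J. C. Taylor, \emph{Compactifications of symmetric spaces}. Birkh\"auser, 1998.
\bibitem{Hu} G. A. Hunt, Markoff chains and Martin boundaries. \emph{Illinois J. Math.} 4 (1960).
\bibitem{Ig} I. Ignatiouk-Robert, Martin boundary of a killed random walk on $\Z_+^d$. arXiv:0909.3921.
\bibitem{Iz} M. Izumi, Non-commutative Poisson boundaries and compact quantum group actions. \emph{Adv. Math.} 169 (2002).
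\bibitem{INT} M. Izumi, S. Neshveyev and L. Tuset, Poisson boundary of the dual of $\SU_q(n)$. \emph{Comm. Math. Phys.} 262 (2006).
\bibitem{J2} B. Jordans, A classification of $\SU(d)$-type \cst-tensor categories. \emph{Internat. J. Math.} 25 (2014).
\bibitem{J1} B. Jordans, Convergence to the boundary for random walks on discrete quantum groups and monoidal categories. \emph{M\"unster J. Math.} 10 (2017). arXiv:1607.02414.
\bibitem{KW} D. Kazhdan and H. Wenzl, Reconstructing monoidal categories. \emph{Adv. Soviet Math.} 16 (1993).
\bibitem{LLP} C. Lecouvey, E. Lesigne and M. Peign\'e, Random walks in Weyl chambers and crystals. arXiv:1010.2341.
\bibitem{MN} S. Malacarne and S. Neshveyev, Martin boundaries of the duals of free unitary quantum groups. \emph{Compos. Math.} 155 (2019).
\bibitem{NT2} S. Neshveyev and L. Tuset, Quantum random walks and their boundaries. \emph{RIMS K\^oky\^uroku} 1332 (2003).
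\bibitem{NT1} S. Neshveyev and L. Tuset, The Martin boundary of a discrete quantum group. \emph{J. Reine Angew. Math.} 568 (2004).
\bibitem{NT3} S. Neshveyev and L. Tuset, \emph{Compact quantum groups and their representation categories}. Soc. Math. France, 2013.
\bibitem{NY1} S. Neshveyev and M. Yamashita, Twisting the $q$-deformations of compact semisimple Lie groups. \emph{J. Math. Soc. Japan} 67 (2015).
\bibitem{NY2} S. Neshveyev and M. Yamashita, Poisson boundaries of monoidal categories. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).
\bibitem{NS} P. Ney and F. Spitzer, The Martin boundary for random walk. \emph{Trans. Amer. Math. Soc.} 121 (1966).
\bibitem{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, Representations of complex semi-simple Lie groups and Lie algebras. \emph{Ann. of Math.} 85 (1967).
\bibitem{So} P. So\l tan, Quantum $\SO(3)$ groups and quantum group actions on $M_2$. \emph{J. Noncommut. Geom.} 4 (2010).
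\bibitem{St} J. Stokman, The quantum orbit method for generalized flag manifolds. arXiv:math/0206245.
\bibitem{Ta} M. Takeuchi, Relative Hopf modules: equivalences and freeness criteria. \emph{J. Algebra} 60 (1979).
\bibitem{To} R. Tomatsu, A characterization of right coideals of quotient type and its application to classification of Poisson boundaries. \emph{Comm. Math. Phys.} 275 (2007).
\bibitem{VVa} S. Vaes and N. Vander Vennet, Identification of the Poisson and Martin boundaries of orthogonal discrete quantum groups. \emph{J. Inst. Math. Jussieu} 7 (2008).
\bibitem{VVe} S. Vaes and R. Vergnioux, The boundary of universal discrete quantum groups, exactness, and factoriality. \emph{Duke Math. J.} 140 (2007).
\end{thebibliography}

\end{document}
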